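\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[left=3.2cm,top=3.2cm,right=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qbar}{\overline{\qq}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\hp}{\mathrm{h}_F^+}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Vor}{\operatorname{Vor}}

\numberwithin{equation}{section}
\subjclass[2020]{11G10, 11G50, 14G40, 14K25}

\begin{document}

\title[Faltings height and small rational points]{Faltings height and N\'eron--Tate height of a rational point}
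\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the N\'eron--Tate height of a non-torsion rational point on a $g$-dimensional abelian variety over a number field of bounded degree, in terms of the stable Faltings height $h$. The known unconditional bounds have order $h^{-2g}$. We obtain $h^{-1}$, in every dimension, as soon as there is one place of potentially good reduction above a fixed prime. With no hypothesis on the reduction we obtain $h^{-g-2/5}$ for points generating a principally polarized abelian variety, and in the simple case we lower the bound for the rational torsion from $h^g$ to $h^{g/2}$. The proofs rest on an abelian analogue of Mignotte's inequality and on the tropical moments at the places of bad reduction.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq 1$ over a number field $k$ of degree $d$, and let $L$ be a symmetric ample line bundle on $A$. Write $\h'_L$ for the N\'eron--Tate height attached to $L$ and $\h_F(A)$ for the stable Faltings height, and put $\hp(A)=\max\{1,\h_F(A)\}$.

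For a principal polarization, de Jong and Shokrieh \cite{djs} found the exact relation between $\h_F(A)$ and the N\'eron--Tate height of a theta divisor. The corresponding question for rational points is the subject of the \emph{Lang--Silverman conjecture} \cite{sil}. It predicts an inequality
\[ \h'_L(P) \geq c(g,k)\, \hp(A) \]
with $c(g,k)>0$, for all $P\in A(k)$ whose multiples are Zariski dense in $A$.

Over function fields of characteristic zero the conjecture is a theorem of Hindry and Silverman \cite{hs} for $g=1$, and of Looper and Yap \cite{ly} in general. Over number fields it is open. For semistable $A$, Gao and Gu \cite{gg} deduce it from a generalized Szpiro conjecture.

The unconditional bounds that apply to all $A$ decay with the Faltings height, at a rate that grows with the dimension. They go back to Masser \cite{masser} and David \cite{david}, and the best ones known to us are those of Gaudron and R\'emond \cite{gr}. For fixed $g$ and $d$ they read
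\begin{equation} \label{known}
\h'_L(P) \geq c(g,d)\, \hp(A)^{-2g} \, , \qquad \# A(k)_{\mathrm{tors}} \leq C(g,d)\, \hp(A)^{g} \, ,
\end{equation}
where $P\in A(k)$ is non-torsion. The papers \cite{david, gr, gg} also contain refinements, which gain on \eqref{known} when suitable local terms account for a substantial part of $\h_F(A)$.

\subsection{Main results}
We do not prove the Lang--Silverman conjecture: our bounds, too, involve negative powers of $\hp(A)$. What we show first is that the dimension can be removed from the exponent in \eqref{known} by looking at a single place.

Let $v$ be a non-archimedean place of $k$. For $P\in A(k)$, let $\nu_v(P)$ be the order of the reduction of $P$ in the special fiber of the N\'eron model at $v$. Let $t_v$ be the toric rank of the reduction of $A$ at a place above $v$, in a finite extension over which $A$ is semistable. Thus $t_v=0$ means that the reduction at $v$ is potentially good.

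\begin{mainthm} \label{thmA}
Let $A$ be an abelian variety of dimension $g$ over a number field $k$ of degree $d$, let $L$ be a symmetric ample line bundle on $A$, and let $v$ be a place of $k$ above the prime $p$. Every non-torsion point $P\in A(k)$ satisfies
\begin{itemize}
\item[(a)] $\h'_L(P) \geq c(g,d)\, \nu_v(P)^{-2}\, \hp(A)^{-1}$;
\item[(b)] $\h'_L(P) \geq c(g,d,p)\, \hp(A)^{-2t_v-1}$.
\end{itemize}
In particular, if $A$ has potentially good reduction at $v$, then
\[ \h'_L(P)\, \hp(A) \geq c(g,d,p) > 0 \, . \]
\end{mainthm}

The polarization is arbitrary here, and $P$ need not generate $A$. Our second result makes no assumption on the reduction. It halves the second exponent in \eqref{known} and nearly halves the first.

\begin{mainthm} \label{thmB}
Let $(A,\lambda)$ be a principally polarized abelian variety of dimension $g$ over a number field $k$ of degree $d$, and let $L$ be a symmetric line bundle on $A_{\qbar}$ defining $\lambda$.
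\begin{itemize}
\item[(a)] If the multiples of $P\in A(k)$ are Zariski dense in $A$, then
\[ \h'_L(P) \geq c(g,d)\, \hp(A)^{-g-2/5} \, . \]
\item[(b)] If $A$ is geometrically simple, then
\[ \# A(k)_{\mathrm{tors}} \leq C(g,d)\, \hp(A)^{g/2} \, . \]
\end{itemize}
\end{mainthm}

Stronger statements are known for elliptic curves, so the interest of both theorems lies in the case $g\geq 2$.

\subsection{Intersections with the zero section}
Theorem~\ref{thmA} comes from an inequality in which the degree of $k$ plays no role. Suppose that $A$ is semistable over $k$, with N\'eron model $\nn$, and let $P\in A(k)$ be non-zero. For a non-archimedean place $v$ with prime ideal $\pp_v$ of norm $Nv$, let $i_v(P)$ be the largest integer $i\geq 0$ such that $P$ vanishes in $\nn(\oo_k/\pp_v^i)$. The number
\[ \iota(P) = \frac{1}{[k:\qq]} \sum_{v} i_v(P) \log Nv \]
is the normalized intersection number of $P$ with the zero section. It does not change when $k$ is enlarged, and so it is defined for every non-zero point of an abelian variety over $\qbar$.

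\begin{mainthm} \label{thmC}
Let $\varepsilon>0$. Let $A$ be an abelian variety of dimension $g$ over $\qbar$ with a symmetric ample line bundle $L$. If $P\in A(\qbar)$ is non-torsion and $\iota(P)\geq\varepsilon$, then
\[ \h'_L(P) \geq c(g,\varepsilon)\, \frac{\iota(P)^2}{\iota(P)+\hp(A)} \, . \]
\end{mainthm}

Consequently, all non-torsion points satisfy
\[ \iota(P) \leq \varepsilon + C(g,\varepsilon) \Bigl( \h'_L(P) + \sqrt{\h'_L(P)\,\hp(A)} \, \Bigr) \, . \]
Liouville's inequality gives only a bound of order $\h'_L(P)+\hp(A)$. The square root is the one found by Mignotte \cite{mig} in the distance from $1$ of an algebraic number of small height.

\subsection{The Lehmer problem}
One may also fix $A$ and let the degree $d$ grow. The classical bound for general $A$, due to Masser, has order $d^{-2g-1}(\log 2d)^{-2g}$; see \cite{gr}. A single place with small residue field again frees the exponent from the dimension.

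\begin{mainthm} \label{thmD}
Let $A$ be an abelian variety over a number field $k_0$ with a symmetric ample line bundle $L$. Let $v_0$ be a place of good reduction, let $f\geq 1$, and let $g_0$ be the least dimension of a simple factor of $A_{\qbar}$. There is a constant $c>0$ with the following property. If $k/k_0$ is an extension of degree $d$ having a place above $v_0$ of residue degree at most $f$, then every non-torsion $P\in A(k)$ satisfies
\[ \h'_L(P) \geq c\, d^{-2-1/g_0} (\log 2d)^{-1-1/g_0} \, . \]
\end{mainthm}

\subsection{Methods and their sources}
The proof of Theorem~\ref{thmC} is modeled on the treatment of Mignotte's inequality by Mignotte and Waldschmidt \cite{mw}, which uses Schneider's method with Laurent's interpolation determinants \cite{laurent}. We evaluate products of a polynomial in $n$ and a theta function at the points $(n,nP)$. A bounded number of theta functions is enough, and the size of the determinant is carried by the polynomials. This is why $g$ enters only the constants.

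The bound in Theorem~\ref{thmA}(a) is weak when the group of components at $v$ is large. In that case the \emph{tropical moment} at $v$, which gives the local term in the formula of \cite{djs}, is large too, and a second determinant shows that there are few small points. Theorem~\ref{thmB} results from playing the two estimates against each other. The second one (Proposition~\ref{counting}) is a non-archimedean counterpart of results in \cite{david, gr} and is close to the counting theorem of \cite{gg}; it involves one place and no Szpiro ratio. The idea of confining small points to a small part of the skeleton comes from \cite{hs}, and determinants of sections serve a similar purpose in \cite{ly}.

\subsection{Structure of the paper}
Sections~\ref{sec:theta} and~\ref{sec:zero} provide theta functions of small height and two zero estimates. In Section~\ref{sec:formal} we estimate a determinant on the formal group, and in Section~\ref{sec:proofC} we deduce Theorems~\ref{thmC} and~\ref{thmD}. Section~\ref{sec:tropical} deals with tropical moments, which we use in Section~\ref{sec:count} to count small points. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:proofAB}.

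\subsection*{Notation and terminology}
We follow the normalizations of \cite{djs}. For a number field $k$, the set $M(k)$ is the disjoint union of the set $M(k)_0$ of non-archimedean places and the set $M(k)_\infty$ of complex embeddings. We write $\cc_v$ for the completed algebraic closure of $k_v$. A uniformizer at $v\in M(k)_0$ has absolute value $Nv^{-1}$, and $\cc$ carries its usual absolute value. Translation by a point $y$ is written $T_y$.

The letters $c$ and $C$ denote positive constants, which may change from line to line and depend only on the indicated parameters.

\section{Theta functions of small height} \label{sec:theta}

Throughout Sections~\ref{sec:theta}--\ref{sec:formal} we let $A$ be an abelian variety of dimension $g$, semistable over a number field $k$. We let $L$ be a rigidified symmetric line bundle on $A$ defining a principal polarization, and $s$ a non-zero global section of $L$. We enlarge $k$ whenever points or sections need to be rational.

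\subsection{Canonical metrics}
The bundle $L$ and its powers carry a canonical metric $\|\cdot\|_v$ at each $v\in M(k)$; see \cite[Sections~5 and~12]{djs}. For $x\in A(k)$ and non-zero $\ell$ in the fiber $L_x$ one has
\begin{equation} \label{product}
\sum_{v\in M(k)} \log\|\ell\|_v = -[k:\qq]\, \h'_L(x) \, .
\end{equation}
Suppose that $f_1,\dots,f_r\colon A\to A$ are composites of translations and of multiplications by positive integers. By the functoriality of N\'eron functions \cite[Section~11.1]{lang}, any isomorphism $\bigotimes_i f_i^*L\cong L^{\otimes m}$ multiplies the metrics at $v$ by a constant $c_v$, and $c_v=1$ for almost all $v$.

For a non-zero global section $\sigma$ of $L^{\otimes m}$ we let $\|\sigma\|_{v,\sup}$ be the supremum of its norm on $A(\cc_v)$, and we define its \emph{height} by
\[ \eta(\sigma) = \frac{1}{[k:\qq]} \sum_{v\in M(k)} \log\|\sigma\|_{v,\sup} \, . \]
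This number is unchanged when $\sigma$ is rescaled or $k$ is enlarged, and we have $\eta(\sigma\sigma')\leq\eta(\sigma)+\eta(\sigma')$.

\subsection{Determinants}
Let $x_1,\dots,x_R\in A(k)$, let $\sigma_1,\dots,\sigma_R$ be non-zero global sections of $L^{\otimes m}$, and let $a_{ij}\in\zz$. Then
\[ \varDelta = \det\bigl(a_{ij}\,\sigma_j(x_i)\bigr)_{1\leq i,j\leq R} \]
is an element of the line $\bigotimes_i L_{x_i}^{\otimes m}$.

\begin{lem} \label{liouville}
Assume that $\varDelta\neq 0$. Let $\gamma_v$ for $v\in M(k)_0$ be real numbers, almost all zero, such that
\begin{equation} \label{gain}
\|\varDelta\|_v \leq \ee^{-R\gamma_v} \prod_j \|\sigma_j\|_{v,\sup} \, .
\end{equation}
Then
\[ \frac{1}{[k:\qq]} \sum_{v\in M(k)_0} \gamma_v \leq m \max_i \h'_L(x_i) + \max_j \eta(\sigma_j) + \log R + \log \max_{i,j} |a_{ij}| \, . \]
\end{lem}

\begin{proof}
At $v\in M(k)_\infty$ we have $\|\varDelta\|_v\leq (R\max|a_{ij}|)^R\prod_j\|\sigma_j\|_{v,\sup}$. By \eqref{product} the sum of $\log\|\varDelta\|_v$ over $M(k)$ equals $-[k:\qq]\,m\sum_i\h'_L(x_i)$. Insert the upper bounds and divide by $R\,[k:\qq]$.
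\end{proof}

By the ultrametric inequality, the choice $\gamma_v=0$ is always allowed in \eqref{gain}.

\subsection{Explicit sections}

\begin{lem} \label{height_theta}
There is a constant $c_1(g)>0$ such that $\eta(s)\leq c_1(g)\,\hp(A)$.
\end{lem}

\begin{proof}
Put $\kappa_0=\log(\pi\sqrt2)$. The key formula of Moret-Bailly and Bost \cite{mb, bost}, in the form given by \cite[Theorem~13.1, Corollaries~10.4 and~10.7]{djs}, states that
\[ \sum_{v\in M(k)_0} \log\|s\|_{v,\sup} + \sum_{v\in M(k)_\infty} \log\|s\|_{v,L^2} = \frac{[k:\qq]}{2} \bigl( \h_F(A)+\kappa_0\, g \bigr) \, , \]
where the $L^2$-norms refer to the Haar measure of mass one. It remains to compare the two norms at $v\in M(k)_\infty$.

Give the tangent space of $A(\cc_v)$ the hermitian norm $|\cdot|$ of the polarization. The period lattice then has covolume one. Let $\rho_v$ be the length of a shortest non-zero period and put $r=\min\{1,\rho_v/2\}$. For each $x\in A(\cc_v)$ there is an entire function $f$ with $\|s(x+z)\|_v^2=|f(z)|^2\ee^{-\pi|z|^2}$. The ball $|z|<r$ embeds in $A(\cc_v)$, so the sub-mean value inequality for $|f|^2$ gives
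\[ \|s\|_{v,L^2}^2 \geq \ee^{-\pi}\, \frac{\pi^g r^{2g}}{g!}\, \|s(x)\|_v^2 \, . \]
Hence $\log\|s\|_{v,\sup}\leq\log\|s\|_{v,L^2}+C(g)(1+\rho_v^{-2})$. We conclude by the matrix lemma \cite{masser, aut}, according to which the average of $\rho_v^{-2}$ over $M(k)_\infty$ is at most $C(g)\,\hp(A)$.
\end{proof}

\begin{lem} \label{sections}
The following statements hold over $\qbar$.
\begin{itemize}
\item[(a)] For each $n\geq 1$, the space $H^0(A,L^{\otimes n^2})$ has a basis of sections of height at most $c_1(g)\,\hp(A)$.
\item[(b)] Given finitely many irreducible subvarieties $W_i\subset A$ of positive dimension, there are two sections of $L^{\otimes 2}$, of height at most $2c_1(g)\,\hp(A)$, whose restrictions to each $W_i$ are linearly independent.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $\sigma$ corresponds to $\bigotimes_{i=1}^r f_i^*s$ under an isomorphism $\bigotimes_i f_i^*L\cong L^{\otimes m}$, where $f_i(x)=n_ix+y_i$ and the $y_i$ are torsion points. Then
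\[ \|\sigma(x)\|_v=c_v\prod_i\|s(f_i(x))\|_v \, . \]
Applying \eqref{product} with $x$ a torsion point where $\sigma$ does not vanish, we find $\sum_v\log c_v=0$. Therefore $\eta(\sigma)\leq r\,\eta(s)$.

For (a), recall that $[n]_*\oo_A$ is the direct sum of the $n$-torsion line bundles. As $L$ is principal, it follows that
\[ H^0(A,[n]^*L) = \bigoplus_{y\in A[n]} [n]^* H^0(A,T_y^*L) \, . \]
Thus the sections $[n]^*T_y^*s$ yield a basis of $H^0(A,L^{\otimes n^2})$, and we apply the above with $r=1$.

For (b), let $\sigma_y\in H^0(A,L^{\otimes 2})$ correspond to $T_y^*s\otimes T_{-y}^*s$. The map $y\mapsto[\sigma_y]$ is a morphism from $A$ to the linear system $|L^{\otimes 2}|$. The span of the $\sigma_y$ is stable under the theta group, which acts irreducibly \cite[\S1]{mum}, so the $\sigma_y$ span $H^0(A,L^{\otimes 2})$. Since $A$ is irreducible and its torsion points are dense, any finite union of proper subspaces misses $\sigma_y$ for some torsion point $y$.

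As $L^{\otimes 2}$ is ample and globally generated, restriction of its sections to each $W_i$ has rank at least two. We can therefore first choose a torsion point $y$ such that $\sigma_y$ is non-zero on every $W_i$, and then a torsion point $y'$ such that $\sigma_{y'}$ is not a multiple of $\sigma_y$ on any $W_i$.
\end{proof}

\section{Zero estimates} \label{sec:zero}

The two estimates below belong to the theory of zero estimates on group varieties; see \cite{phi}. We prove them by the short argument of Moreau \cite{moreau}. In this section we work over $\qbar$.

\begin{lem} \label{bezout}
Let $M$ be an ample line bundle on an irreducible projective variety $X$ of dimension $n$. An intersection of effective Cartier divisors, all numerically equivalent to $M$, has at most $(M^n)$ irreducible components.
\end{lem}

\begin{proof}
Finitely many of the divisors cut out the intersection as a set. Start with the list $\{X\}$ and take these divisors in turn. At each step, replace every member $W$ of the list that is not contained in the divisor by the components of its intersection with the divisor. The sum of the $M$-degrees does not increase, each degree is a positive integer, and the final list includes all the components to be counted.
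\end{proof}

For $m\geq 1$ we put
\[ K(m)=(g+1)\,(g+1)!\; m^g \, . \]

\begin{prop} \label{zero_progression}
Let $P\in A(\qbar)$ and let $B$ be the Zariski closure of $\zz P$. Let $\sigma_0,\dots,\sigma_{D-1}\in H^0(A,L^{\otimes m})$, and assume that
\[ \sum_{a<D} n^a \sigma_a(nP)=0 \qquad \text{for } n=0,1,\dots,K(m)D \, . \]
Then there is a connected component of $B$ on which all the $\sigma_a$ vanish.
\end{prop}

\begin{proof}
We may assume that $F=\sum_a T^a\sigma_a$ is non-zero. View it as a section of the ample bundle $\oo(D)\boxtimes L^{\otimes m}$ on $\mathbb{P}^1\times A$, and let $Z$ be its divisor. The top self-intersection number of this bundle is $N=(g+1)!\,Dm^g$. The automorphism $\gamma(T,x)=(T+1,x+P)$ preserves its numerical class. Put $O=\{(n,nP) : n\in\zz\}$ and
\[ Z_i=\bigcap_{0\leq n\leq iN}\gamma^{-n}Z \, , \qquad 0\leq i\leq g+1 \, . \]
By assumption each $Z_i$ contains the origin. Let $d_i$ be the largest dimension of a component of $Z_i$ that meets $O$. Then $g\geq d_0\geq\dots\geq d_{g+1}\geq 0$, and so $d_i=d_{i+1}$ for some $i\leq g$.

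Let $W$ be a component of $Z_{i+1}$ of dimension $d_i$ meeting $O$. For $0\leq n\leq N$ the variety $\gamma^nW$ lies in $Z_i$ and meets $O$, hence it is a component of $Z_i$. By Lemma~\ref{bezout} two of these $N+1$ varieties coincide. Thus $\gamma^eW=W$ for some $e\geq 1$, and $F(n,nP)=0$ for all $n$ in some residue class $b+e\zz$.

Let $B_e$ be the closure of $e\zz P$. The closure of $\zz\cdot(e,eP)$ is a subgroup of $\mathbb{G}_a\times B_e$ that surjects onto both factors. These factors have no non-trivial common quotient, so the subgroup is all of $\mathbb{G}_a\times B_e$. Hence all the $\sigma_a$ vanish on $bP+B_e$. This set is a union of components of $B$, since $B_e$ has finite index in $B$.
\end{proof}

We call a subset $S\subset A(\qbar)$ \emph{separated} if no difference of two distinct elements of $S$ lies in a proper abelian subvariety of $A_{\qbar}$. We write $S(i)$ for the set of sums of $i$ elements of $S$, with $S(0)=\{0\}$.

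\begin{prop} \label{zero_sumset}
Let $S$ be a finite separated set with $0\in S$ and $\#S>g!\,m^g$. Then no non-zero section of $L^{\otimes m}$ vanishes on $S(g)$.
\end{prop}

\begin{proof}
Suppose that $Z$ is the divisor of such a section, and put $Z_i=\bigcap_{x\in S(i)}(Z-x)$ for $0\leq i\leq g$. These sets decrease and contain the origin, and $\dim Z_0=g-1$. So $\dim Z_i=\dim Z_{i+1}$ for some $i<g$. Choose a component $W$ of $Z_{i+1}$ of this dimension, and consider
\[ V=\{x\in A : x+W\subset Z_i\}=\bigcap_{w\in W}(Z_i-w) \, . \]
We have $S\subset V$. For $x\in V$ the variety $x+W$ is a component of $Z_i$. Hence $V$ is a finite union of cosets of the identity component of the stabilizer of $W$, which is a proper abelian subvariety. By Lemma~\ref{bezout} there are at most $g!\,m^g$ cosets, and each contains at most one point of $S$. This is a contradiction.
\end{proof}

\section{Determinants on the formal group} \label{sec:formal}

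The next estimate is the source of the gain in Theorem~\ref{thmC}. Its exponent is quadratic in the size of the determinant whatever the dimension of $A$, because the points $nP$ depend on a single parameter.

\begin{prop} \label{formal_det}
Let $v\in M(k)_0$ and let $P\in A(k)$ be non-zero. Let $n_1,\dots,n_R$ and $a_1,\dots,a_R$ be non-negative integers, let $\sigma_1,\dots,\sigma_R\in H^0(A,L^{\otimes m})$ be non-zero, and put
\[ \varDelta=\det\left(\binom{n_i}{a_j}\sigma_j(n_iP)\right)_{1\leq i,j\leq R} \, , \qquad E=\frac{R(R-1)}{2}-\sum_j a_j \, . \]
Then $\|\varDelta\|_v\leq Nv^{-i_v(P)E}\prod_j\|\sigma_j\|_{v,\sup}$.
\end{prop}

\begin{proof}
We may assume that $r=i_v(P)$ is positive. Let $\oo_v$ be the valuation ring of $k_v$, with uniformizer $\varpi$, and let $G$ be the identity component of the N\'eron model over $\oo_v$. The bundle $L$ has a cubical extension $\mathcal{L}$ to $G$. For a point $x$ of $G$ with values in $\oo_v$, or in an unramified extension of it, the lattice $x^*\mathcal{L}$ defines the canonical norm on $L_x$; see \cite[Section~6 and Proposition~10.2]{djs}.

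Choose an affine open $U\subset G$ containing the origin of the special fiber, and a generator $u$ of $\mathcal{L}^{\otimes m}$ on $U$. After rescaling $\sigma_j$ we can write $\sigma_j=\varphi_ju$, where $\varphi_j\in\oo(U)$ is not divisible by $\varpi$. As $U$ is smooth over $\oo_v$, the function $\varphi_j$ takes a unit value at some point over an unramified extension. Hence $\|\sigma_j\|_{v,\sup}\geq 1$. All the points $nP$ lie in $U(\oo_v)$, so it suffices to prove that
\begin{equation} \label{to_show}
\det\left(\binom{n_i}{a_j}\varphi_j(n_iP)\right)\in\varpi^{rE}\oo_v \, .
\end{equation}

Let $\oo_v[[X_1,\dots,X_g]]$ be the completion of $\oo(U)$ along the zero section, with formal group law $F$. The point $P$ has coordinates $y\in(\varpi^r\oo_v)^g$. Since $F(X,0)=X$, the operator
\[ \varphi(X)\longmapsto\varphi(F(X,y))-\varphi(X) \]
maps $\oo_v[[X]]$ into $\varpi^r\oo_v[[X]]$. Write $\delta$ for the forward difference operator on sequences, and put $f_j(n)=\varphi_j(nP)$. It follows that $\delta^\ell f_j$ takes values in $\varpi^{r\ell}\oo_v$ for all $\ell\geq 0$.

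Now consider the Newton expansion
\[ \binom{n}{a_j}f_j(n)=\sum_{\ell\geq 0}\binom{n}{\ell}c_{\ell j} \, . \]
By the Leibniz rule for $\delta$, we have $c_{\ell j}=0$ for $\ell<a_j$, and
\[ c_{\ell j}=\binom{\ell}{a_j}(\delta^{\ell-a_j}f_j)(a_j)\in\varpi^{r(\ell-a_j)}\oo_v \qquad \text{for } \ell\geq a_j \, . \]
The Cauchy--Binet formula expresses the determinant in \eqref{to_show} as an integral linear combination of the minors $\det(c_{\ell_i j})$ with $0\leq\ell_1<\dots<\ell_R$. Such a minor has valuation at least $r(\sum_i\ell_i-\sum_ja_j)\geq rE$.
\end{proof}

\section{Proof of Theorems~\ref{thmC} and~\ref{thmD}} \label{sec:proofC}

Both theorems follow from one explicit inequality, applied to different families of sections.

\subsection{The basic inequality}

\begin{prop} \label{basic}
Let $(A,L)$ be as in Section~\ref{sec:theta} and let $P\in A(\qbar)$ be non-torsion. Let $\sigma_1,\dots,\sigma_q$ be sections of $L^{\otimes m}$ of height at most $\eta$, where $\eta>0$. Assume that they are linearly independent on each connected component of the Zariski closure of $\zz P$. Put $K=K(m)$ and $w=(q-1)\,\iota(P)/8$. If $w\geq\log(\ee K)$, then
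\[ \h'_L(P)\geq\frac{w^2}{mK^2(w+\eta)} \, . \]
\end{prop}

\begin{proof}
Let $D\geq 1$ be an integer and put $R=qD$. By Proposition~\ref{zero_progression}, the $R$ functions
\[ n\longmapsto\binom{n}{a}\sigma_j(nP) \, , \qquad 0\leq a<D \, , \quad 1\leq j\leq q \, , \]
are linearly independent on $\{0,1,\dots,KD\}$. So we can choose $n_1,\dots,n_R$ in this range at which their determinant $\varDelta$ is non-zero.

The exponent in Proposition~\ref{formal_det} is
\[ E=\frac{R(R-1)}{2}-\frac{R(D-1)}{2}=\frac{R(q-1)D}{2} \, . \]
Thus \eqref{gain} holds with $\gamma_v=\frac12(q-1)D\,i_v(P)\log Nv$. The binomial coefficients that occur are at most $K^aD^a/a!\leq(\ee K)^D$. Lemma~\ref{liouville} now gives
\[ 4wD\leq mK^2D^2\,\h'_L(P)+\eta+\log(qD)+D\log(\ee K) \, . \]
Since $q\leq m^g\leq K$, we have $\log(qD)\leq D\log(\ee K)\leq wD$. Therefore
\[ 2wD\leq mK^2D^2\,\h'_L(P)+\eta \, . \]
Take $D=\lceil\eta/w\rceil$. We obtain $w\leq mK^2D\,\h'_L(P)$, and $D\leq(w+\eta)/w$.
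\end{proof}

\subsection{Zarhin's trick} \label{sec:zarhin}
Let $A$ be an abelian variety with a polarization $\lambda$ of any degree, and put $Z=(A\times A^t)^4$. There are a principal polarization $\lambda_Z$ of $Z$ and an isogeny $A^8\to Z$ that pulls $\lambda_Z$ back to $\lambda\times\dots\times\lambda$, both defined over the field of definition of $(A,\lambda)$; see \cite[Remark~16.12]{milne}. Restricting to the first factor gives a homomorphism $f\colon A\to Z$ with finite kernel such that $f^*\lambda_Z=\lambda$. The N\'eron--Tate height of a symmetric ample bundle depends only on its polarization, so $f$ preserves these heights. By \cite[Corollaire~2.1.3]{ray} we have $\h_F(A^t)=\h_F(A)$, whence $\h_F(Z)=8\,\h_F(A)$.

\begin{proof}[Proof of Theorem~\ref{thmC}]
The map $f$ extends to the N\'eron models, so $\iota(f(P))\geq\iota(P)$. The right-hand side of the asserted inequality increases with $\iota(P)$. At the cost of replacing $g$ by $8g$, we may thus assume that $L$ defines a principal polarization.

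As $K(m)$ is a polynomial in $m$, there is an integer $J=J(g,\varepsilon)\geq 1$ with
\[ J\varepsilon/8\geq\log\bigl(\ee K(2J)\bigr) \, . \]
The components of the closure of $\zz P$ have positive dimension. Let $\sigma,\sigma'$ be the sections that Lemma~\ref{sections}(b) provides for these components. On each component $\sigma/\sigma'$ is a non-constant rational function, so the $J+1$ sections $\sigma^j\sigma'^{\,J-j}$ of $L^{\otimes 2J}$ with $0\leq j\leq J$ are linearly independent there. Their heights are at most $\eta=2Jc_1(g)\,\hp(A)$. Proposition~\ref{basic} applies with $m=2J$ and $w=J\iota(P)/8$, and gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
In this proof, constants may depend on $A$, $k_0$, $L$, $v_0$ and $f$. After a finite extension of $k_0$, which affects $f$ by a bounded factor, there is an isogeny from $A$ to a product of geometrically simple principally polarized abelian varieties. The image of $P$ in some factor is non-torsion, and its height is at most a constant times $\h'_L(P)$. Hence we may assume that $(A,L)$ is geometrically simple and principally polarized, of dimension $g\geq g_0$.

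The order of the reduction of $P$ at the given place is bounded. Replacing $P$ by a bounded multiple, we may assume that $\iota(P)\geq c/d$. Its multiples are Zariski dense in $A$.

Let $C_0$ be a large constant, and let $n$ be the least integer for which $q=n^{2g}$ is at least $C_0\,d\log 2d$. We apply Proposition~\ref{basic} with $m=n^2$ and the basis from Lemma~\ref{sections}(a). Here $K=(g+1)(g+1)!\,q$, the number $\eta$ is a constant, and $w\geq cq/d$. For $C_0$ large enough we have $w\geq\log(\ee K)\geq 1$. We find
\[ \h'_L(P)\geq\frac{w}{mK^2(1+\eta)}\geq c\,d^{-1}q^{-1-1/g}\geq c\,d^{-2-1/g}(\log 2d)^{-1-1/g} \, . \qedhere \]
\end{proof}

\section{Tropical moments} \label{sec:tropical}

Let $(A,\lambda)$ be a principally polarized abelian variety of dimension $g$, semistable over $k$. Fix $v\in M(k)_0$ and write $t=t_v$.

\subsection{The skeleton}
We collect what we need from \cite{djs}. The canonical skeleton of $A$ at $v$ is a real torus $\varSigma=Y_\rr/Y$, where $Y$ is a lattice of rank $t$ with a $\zz$-valued positive definite inner product. We write $|y|$ for the distance in $\varSigma$ from $y$ to the origin, and $\Vor\subset Y_\rr$ for the Voronoi cell of the origin. Half the tropical moment of $\varSigma$ is
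\[ I_v=\frac12\int_\varSigma|y|^2\,\mathrm{d}\mu_H(y) \, , \]
where $\mu_H$ is the Haar measure of mass one. Under a finite extension of $k$ the inner product, and with it $I_v$, is multiplied by the ramification index.

The retraction $\tau\colon A(\cc_v)\to\varSigma$ is a group homomorphism. The uniformization of $A$ by a divisible group \cite[Section~7]{djs} shows that $\tau$ maps $A[m]$ onto $\varSigma[m]$ for all $m$. We use three further facts.

\begin{itemize}
\item[(i)] The order of the geometric group of components $\varPhi_v$ of the N\'eron model is the discriminant of $Y$, that is, $\operatorname{vol}(\Vor)^2$; see \cite[Corollary~7.2]{djs}.
\item[(ii)] Let $L$ and $s$ be as in Section~\ref{sec:theta}. There is $\kappa\in\varSigma$ such that
\[ \log\|s(x)\|_v\leq\log\|s\|_{v,\sup}-\tfrac12\,|\tau(x)-\kappa|^2\log Nv \]
for all $x\in A(\cc_v)$. Indeed, equality holds on the skeleton by \cite[Lemma~5.1 and proof of Theorem~11.1]{djs}, and by \cite[Corollary~10.4]{djs} the norm of $s$ on a fiber of $\tau$ is largest on the skeleton.
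\item[(iii)] By \cite[Theorems~A and~B]{djs}, the number $\h_F(A)+\kappa_0\,g$ is a sum of non-negative terms, one of which is $2I_v\log Nv/[k:\qq]$. Hence
\[ \frac{I_v\log Nv}{[k:\qq]}\leq\frac12\bigl(\h_F(A)+\kappa_0\,g\bigr) \, . \]
\end{itemize}
The inequality in (iii) was first obtained by Wagener; see \cite[Section~1.3]{djs}.

Let $r=\max_{y\in\varSigma}|y|$ be the covering radius of $Y$. The first inequality below is from \cite{gmr}. For bounds on $\#\varPhi_v$ in terms of the Faltings height, compare \cite{hp}.

\begin{lem} \label{radius}
We have $r\leq 2\sqrt{2I_v}$. If $t\geq 1$, then $\#\varPhi_v\leq(32I_v)^t$, and in particular $I_v\geq 1/32$.
\end{lem}

\begin{proof}
Choose $y_0$ with $|y_0|=r$. Then $r\leq|y|+|y_0-y|$ for all $y\in\varSigma$. Taking $L^2$-norms in $y$ gives $r\leq2\sqrt{2I_v}$. The cell $\Vor$ lies in a cube of side $2r$, so (i) yields $\#\varPhi_v\leq(2r)^{2t}\leq(32I_v)^t$.
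\end{proof}

\subsection{Determinants near the origin of the skeleton}

\begin{prop} \label{tropical_det}
Let $m\geq 8$ be prime to $Nv$ and put $R=m^g$. Let $x_1,\dots,x_R\in A(\cc_v)$ satisfy $|\tau(x_i)|\leq r/8$. Then for all global sections $\sigma_1,\dots,\sigma_R$ of $L^{\otimes m}$ we have
\[ \bigl\|\det(\sigma_j(x_i))\bigr\|_v\leq Nv^{-RmI_v/4}\prod_j\|\sigma_j\|_{v,\sup} \, . \]
\end{prop}

\begin{proof}
Let $V$ be the space of sections of $L^{\otimes m}$ over $\cc_v$; its dimension is $R$. For $y\in A[m]$, an isomorphism $T_y^*L^{\otimes m}\cong L^{\otimes m}$ defines an operator $U_y$ on $V$ such that $\|(U_y\sigma)(x)\|_v=c_y\|\sigma(x+y)\|_v$ for a constant $c_y$. The power $U_y^m$ is a scalar, and we rescale $U_y$ so that $U_y^m=1$. Then $c_y=1$ and $|\det U_y|_v=1$. Moreover $U_yU_z$ and $U_{y+z}$ differ by a scalar of absolute value one. Put $\psi=s^{\otimes m}$ and $\psi_y=U_y\psi$.

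We begin by reducing to the sections $\psi_y$. Fix a point $x_0\in A(\cc_v)$ with $s(x_0)\neq0$, and define a linear form on $V$ by $\ell(\sigma)=\sigma(x_0)/\psi(x_0)$. The operator $\varPi\colon\sigma\mapsto\ell(\sigma)\psi$ has trace one. The sum $\sum_yU_y\varPi U_y^{-1}$ commutes with all the $U_z$, and these act irreducibly on $V$ \cite[\S1]{mum}. So the sum is a scalar, and by taking traces we see that the scalar is $m^g$. In other words,
\[ \sigma=m^{-g}\sum_{y\in A[m]}\ell(U_y^{-1}\sigma)\,\psi_y \qquad \text{for all } \sigma\in V \, . \]
As $|m|_v=1$, the coefficients have absolute value at most $\|\sigma\|_{v,\sup}\|s(x_0)\|_v^{-m}$. For a subset $T\subset A[m]$ with $R$ elements, let $\varDelta_T$ be the determinant of the $\psi_y(x_i)$ with $y\in T$, taken in any order. By the Cauchy--Binet formula,
\begin{equation} \label{reduce_to_psi}
\bigl\|\det(\sigma_j(x_i))\bigr\|_v\leq\|s(x_0)\|_v^{-mR}\;\max_T\|\varDelta_T\|_v\;\prod_j\|\sigma_j\|_{v,\sup} \, .
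\end{equation}

The operator $U_z$ acts on the line $\bigwedge^RV$ by a scalar of absolute value one. Hence $\|\varDelta_{T+z}\|_v=\|\varDelta_T\|_v$ for all $z\in A[m]$. For $y\in\varSigma[m]$ put
\[ f(y)=\min_i|\tau(x_i)+y-\kappa| \, . \]
Bounding each column of $\varDelta_{T+z}$ by means of (ii), we get
\[ \log\|\varDelta_T\|_v\leq mR\log\|s\|_{v,\sup}-\frac m2\sum_{y\in T}f(\tau(y+z))^2\log Nv \, . \]
We average this over $z\in A[m]$. With $\|f\|_2^2$ the mean of $f^2$ on $\varSigma[m]$, the result is
\begin{equation} \label{averaged}
\log\|\varDelta_T\|_v\leq mR\log\|s\|_{v,\sup}-\frac{mR}{2}\,\|f\|_2^2\log Nv \, .
\end{equation}

It remains to bound $\|f\|_2$ from below. Let $y$ be uniformly distributed in $\varSigma[m]$, and let $u$ be independent and uniformly distributed in $\frac1m\Vor$. Then $y+u-\kappa$ is uniformly distributed in $\varSigma$, and
\[ |y+u-\kappa|\leq f(y)+\frac r8+\frac rm\leq f(y)+\frac r4 \, . \]
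Taking $L^2$-norms and using Lemma~\ref{radius}, we find $\sqrt{2I_v}\leq\|f\|_2+\frac12\sqrt{2I_v}$. Thus $\|f\|_2^2\geq I_v/2$. Now combine \eqref{reduce_to_psi} and \eqref{averaged}, and let $\|s(x_0)\|_v$ tend to $\|s\|_{v,\sup}$.
\end{proof}

\section{Counting small points} \label{sec:count}

We keep the setting of Section~\ref{sec:tropical}, and assume that $A$ has bad reduction at $v$. Put $d=[k:\qq]$ and
\[ \beta=\frac{I_v\log Nv}{d} \, . \]
Lemma~\ref{radius} and (iii) show that
\begin{equation} \label{beta_range}
\frac{\log 2}{32\,d}\leq\beta\leq C(g)\,\hp(A) \, .
\end{equation}

\begin{prop} \label{counting}
Let $S_0\subset A(k)$ be a finite separated set such that $\h'_L(x-y)\leq\beta/(8g^2)$ for all $x,y\in S_0$. Then
\[ \#S_0\leq C(g,d)\,\bigl(\hp(A)/\beta\bigr)^g \, . \]
\end{prop}

\begin{proof}
By the left inequality in \eqref{beta_range}, there is $m_0=m_0(g,d)\geq 8$ such that $g\log m\leq m\beta/16$ for all $m\geq m_0$. Let $n$ be the least positive integer prime to $Nv$ for which $m=n^2$ exceeds both $m_0$ and $16\,c_1(g)\,\hp(A)/\beta$. Then
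\begin{equation} \label{choice_m}
c_1(g)\,\hp(A)+g\log m<m\beta/8 \, .
\end{equation}
One of any two consecutive integers is prime to $Nv$. Together with the right inequality in \eqref{beta_range}, this gives $m\leq C(g,d)\,\hp(A)/\beta$. It is therefore enough to show that $\#S_0\leq(16g)^g\,g!\,m^g$. Suppose that this fails.

The torus $\varSigma$ is covered by $(16g)^t$ translates of $\frac{1}{16g}\Vor$, each of diameter at most $r/(8g)$. One of them contains the image under $\tau$ of more than $g!\,m^g$ points of $S_0$. Subtract one of these points from all of them. We obtain a separated set $S\subset A(k)$ with $0\in S$ and $\#S>g!\,m^g$, such that
\[ |\tau(x)|\leq r/8 \quad\text{and}\quad \h'_L(x)\leq\beta/8 \qquad\text{for all } x\in S(g) \, . \]

Let $\sigma_1,\dots,\sigma_R$ with $R=m^g$ be the basis of $H^0(A,L^{\otimes m})$ from Lemma~\ref{sections}(a), defined over a finite extension $k'$ of $k$. By Proposition~\ref{zero_sumset} there are $x_1,\dots,x_R\in S(g)$ with $\det(\sigma_j(x_i))\neq0$. The points $x_i$ are rational over $k$, so Proposition~\ref{tropical_det} applies at every place $v'$ of $k'$ above $v$. Hence \eqref{gain} holds with $\gamma_{v'}=\frac14mI_{v'}\log Nv'$ at these places, and with $\gamma_{v'}=0$ elsewhere. We have
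\[ \sum_{v'\mid v}I_{v'}\log Nv'=[k':k]\,I_v\log Nv=[k':\qq]\,\beta \, . \]
Lemma~\ref{liouville} gives
\[ \frac{m\beta}{4}\leq\frac{m\beta}{8}+c_1(g)\,\hp(A)+g\log m \, , \]
which contradicts \eqref{choice_m}.
\end{proof}

\section{Proof of Theorems~\ref{thmA} and~\ref{thmB}} \label{sec:proofAB}

We write $h=\hp(A)$. Recall that $A$ is semistable over $k(A[15])$, an extension whose degree is bounded in terms of $g$. If $A$ is semistable over $k$, then the identity component of the special fiber at $v$ is a semiabelian variety, and therefore
\begin{equation} \label{special_fiber}
\nu_v(P)\leq\#\nn(\oo_k/\pp_v)\leq\bigl(1+\sqrt{Nv}\,\bigr)^{2g}\;\#\varPhi_v \, .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmA}]
(a) The point $Q=\nu_v(P)P$ is non-torsion and vanishes modulo $\pp_v$ in the N\'eron model $\nn$ over $\oo_k$. Let $k'/k$ be an extension over which $A$ is semistable, with N\'eron model $\nn'$. The canonical homomorphism $\nn\otimes\oo_{k'}\to\nn'$ shows that $Q$ vanishes modulo $\pp_v\oo_{k'}$ in $\nn'$. Thus
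\[ \iota(Q)\geq\frac{\log Nv}{d}\geq\frac{\log 2}{d} \, . \]
Theorem~\ref{thmC} with $\varepsilon=(\log2)/d$ gives $\nu_v(P)^2\,\h'_L(P)=\h'_L(Q)\geq c(g,d)/h$.

(b) We may assume that $A$ is semistable over $k$. Note that $Nv\leq p^d$. By (a) and \eqref{special_fiber}, it suffices to show that $\#\varPhi_v\leq C(g,d)\,h^{t_v}$. This is clear if $t_v=0$. Otherwise we use the principally polarized abelian variety $Z$ of Section~\ref{sec:zarhin}. Its toric rank at $v$ is $8t_v$. The monodromy pairings of $A$ and $A^t$ are transposes of each other, so the group of components of $Z$ has order $(\#\varPhi_v)^8$. Applying Lemma~\ref{radius} and fact (iii) of Section~\ref{sec:tropical} to $Z$, we obtain $(\#\varPhi_v)^8\leq(C(g,d)\,h)^{8t_v}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We may again assume that $A$ is semistable over $k$. Choose a place $v$ above $2$, so that $Nv\leq2^d$. All constants below depend only on $g$ and $d$. If $A$ has bad reduction at $v$, then $\beta\geq c\,I_v$, and Lemma~\ref{radius} gives
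\begin{equation} \label{components}
\#\varPhi_v\leq(32I_v)^g \, .
\end{equation}

(a) In the case of good reduction at $v$, Theorem~\ref{thmA} already gives $\h'_L(P)\geq c/h$. (That theorem applies because $L^{\otimes 2}$ is defined over $k$.) In the case of bad reduction, Theorem~\ref{thmA}(a) together with \eqref{special_fiber} and \eqref{components} gives
\begin{equation} \label{first_bound}
\h'_L(P)\geq c\,I_v^{-2g}\,h^{-1} \, .
\end{equation}
On the other hand, the set $\{0,P,\dots,NP\}$ is separated for every $N$, since the multiples of $P$ are Zariski dense. Take for $N$ the integer part of the bound in Proposition~\ref{counting}. The set then has too many elements to satisfy the height condition of that proposition, so $N^2\,\h'_L(P)>\beta/(8g^2)$. Hence
\begin{equation} \label{second_bound}
\h'_L(P)\geq c\,I_v^{2g+1}\,h^{-2g} \, .
\end{equation}
Raise \eqref{first_bound} to the power $2g+1$ and \eqref{second_bound} to the power $2g$, and multiply. The tropical moment cancels, and we are left with
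\[ \h'_L(P)^{4g+1}\geq c\,h^{-(4g^2+2g+1)} \, . \]
This proves (a), because
\[ \frac{4g^2+2g+1}{4g+1}=g+\frac{g+1}{4g+1}\leq g+\frac25 \, . \]

(b) The formal logarithm shows that the kernel of $A(k_v)\to\nn(\oo_k/\pp_v^{d+1})$ is torsion-free. As $\nn$ is smooth, the target has $Nv^{gd}\,\#\nn(\oo_k/\pp_v)$ elements. By \eqref{special_fiber} we arrive at the familiar local bound
\[ \#A(k)_{\mathrm{tors}}\leq C\,\#\varPhi_v \, ; \]
compare \cite{cx}. This settles the case of good reduction at $v$. In the case of bad reduction, \eqref{components} turns it into $\#A(k)_{\mathrm{tors}}\leq C\,I_v^g$. Since $A$ is geometrically simple, the set $A(k)_{\mathrm{tors}}$ is separated, and Proposition~\ref{counting} gives $\#A(k)_{\mathrm{tors}}\leq C\,(h/I_v)^g$. The product of the two bounds is
\[ \bigl(\#A(k)_{\mathrm{tors}}\bigr)^2\leq C\,h^g \, . \qedhere \]
\end{proof}

\end{document}
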